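# Modularity of the Rankin-Selberg product for $\mathrm{GL}(n)\times\mathrm{GL}(n')$ over totally real and CM fields

Claude

*Autonomous unpublished manuscript*

## Contents

1. Introduction
2. Notation and preliminaries
3. Construction of $\boxtimes$
4. Applications

## 1. Introduction

Take primitive cusp forms $f_1,\dots,f_k$ on the upper half-plane, each holomorphic or of Maass type. Let $\alpha_{i,p}^{\pm}$ be the unitarily normalized inverse roots of $f_i$ at a good prime $p$, and put

$$L^*(s,f_1\times\cdots\times f_k)=\prod_p\prod_{\pm}\bigl(1-\alpha_{1,p}^{\pm}\cdots\alpha_{k,p}^{\pm}\,p^{-s}\bigr)^{-1}.$$

Langlands [La] predicted that this Euler product comes from $\mathrm{GL}(2^k)$. More generally, cuspidal representations $\pi,\pi'$ of $\mathrm{GL}(n),\mathrm{GL}(n')$ should have an automorphic tensor product $\pi\boxtimes\pi'$ on $\mathrm{GL}(nn')$.

Ramakrishnan [Ra] proved this for $(n,n')=(2,2)$, and Kim and Shahidi [KS] for $(2,3)$, over every number field. Chenevier and Gan [CG] treated $\mathrm{GL}(2)\times\mathrm{GSp}(4)$. In unbounded degree there are results for regular algebraic representations with regular tensor product. Dieulefait [Di] handled products of holomorphic forms of level one. Arias-de-Reyna, Dieulefait and Pérez [ADP] handled one such form times a self-dual representation. Newton and Thorne [NT] obtained the symmetric powers of holomorphic forms. These last three works use Galois representations and do not reach Maass forms. An analytic approach, resting on a conjectural summation formula, is proposed in [GGHL].

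The main result of this paper (Theorem M, §3) is that $\pi\boxtimes\pi'$ exists for *all* $n,n'$ and *all* cuspidal $\pi,\pi'$ over any totally real or CM field. No algebraicity or self-duality is assumed. The proof meets three obstacles.

The *first* is that the converse theorem of [CoPS] asks for twists by arbitrary cusp forms. We prove a converse theorem for $\mathrm{GL}(N)$ that needs only twists by algebraic forms of one fixed weight on $\mathrm{U}(2N+1)$ (Theorem 3.1.2). We average their functional equations and let the level at one place grow. This forces a Fourier series built from the candidate to concentrate near a few rational points, and an automorphic eigenfunction appears in the limit. The geometry is that of the integrals of Gelbart and Piatetski-Shapiro, in the unitary form of [BAS].

The *second* is that we then need the tensor product of two algebraic forms (Theorem 3.1.1). As in [Di] and [ADP], we join one factor to an automorphically induced form by a chain of congruences. We obtain the chain by showing that a suitable Hecke algebra has connected spectrum. Mazur proved such a statement for modular curves ([Maz, II.10.6]).

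The *third* is that this argument gives no control over the primes in the chain. We therefore choose the level so that an automorphy lifting theorem applies at every prime.

One application of the converse theorem then gives the product of an algebraic form with an arbitrary one. A second gives the product of two arbitrary ones.

As a consequence, the Ramanujan conjecture holds over these fields at all finite places for $\mathrm{GL}(2)$, and at all unramified places for $\mathrm{GL}(3)$ and $\mathrm{GL}(4)$ (Theorem 4.1.1).

The result falls short of the full conjecture in three ways. We do not treat other number fields. For general $n,n'$ we do not show that the summands of $\pi\boxtimes\pi'$ are unitary. At ramified and archimedean places we control only $\gamma$-factors in general.

## 2. Notation and preliminaries

**2.1.** Cuspidal representations are unitary. An *isobaric* representation is a sum $\boxplus_i\,\kappa_i|\det|^{s_i}$ with $\kappa_i$ cuspidal and $s_i\in\mathbb R$. Its summands are determined by almost all of its Langlands classes $A_v$ ([JS]). We say that $\pi\boxtimes\pi'$ *exists* if some isobaric representation is unramified, with class $A_v(\pi)\otimes A_v(\pi')$, at every finite place where $\pi$ and $\pi'$ are unramified.

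The *height* of an adelic vector or matrix is $\|x\|=\prod_v\max(1,|x|_v)$. For a group element, $\|g\|$ is the height of $(g,g^{-1})$. A rational affine subspace has height $\le Y$ if it is cut out by equations of height $\le Y$.

**2.2.** Let $K$ be a CM field, with maximal real subfield $K^+$ and conjugation $c$. An *admissible* extension of $K$ is a field $KF'$, where $F'$ is totally real and is reached from $K^+$ by a tower of cyclic extensions. One may prescribe finitely many completions of such an extension, and make it linearly disjoint from a given field ([CHT, Lemma 4.1.2]). Automorphy of a Galois representation may be checked over an admissible extension on which it stays irreducible ([BLGGT, Lemma 2.2.2]).

Call a cuspidal $\tau$ on $\mathrm{GL}(m)/K$ *algebraic* if it is regular algebraic and $\tau^c\simeq\tau^\vee$. The degree $m$ will always be odd, and we ignore Tate twists. For each isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$ there is a pure Galois representation $r_\ell(\tau)$, compatible with the local correspondence ([BLGGT, Thm. 2.1.1], [Car]). We write $\epsilon$ for the cyclotomic character.

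The *weight* of $\tau$ is its list of Hodge-Tate numbers. The *gap* and the *spread* are the least and greatest distances between two of them at one embedding. *Weight zero* means that they are $0,\dots,m-1$ everywhere. *Steinberg* means an unramified twist of the Steinberg representation.

If $\tau$ has a Steinberg component, then $r_\ell(\tau)$ is irreducible on every open subgroup. For any finite extension $M/K$, [BLGGT, Prop. 5.3.2] then gives:

(2.2.1) $\quad\bar r_\ell(\tau)$ is irreducible over $M(\zeta_\ell)$ for a set of $\ell$ of density one.

Two pure local representations are *potentially connected* if, over a finite extension, they lie on one geometric component of a lifting ring. Above $\ell$ we use the semistable lifting ring. This relation does not depend on the lattices (see the proof of [BLGGT, Lemma 1.4.1]), and it is preserved by tensoring with a third pure representation. In the Fontaine-Laffaille range, crystalline lifting rings are formally smooth and their points are potentially diagonalizable ([BLGGT, §1.4]).

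THEOREM 2.2.2 ([Th, Thm. 5.1], [BLGGT, Thm. 4.2.1]). *Let $r,r'$ be pure, regular, conjugate self-dual geometric representations of $G_K$ of odd dimension $d$. Suppose that $\bar r\simeq\bar r'$, that $\bar r(G_{K(\zeta_\ell)})$ is adequate, and that $r$ is automorphic. Then $r'$ is automorphic in each of two cases:*

(a) *$r$ and $r'$ are potentially connected at every finite place;*

(b) *$\ell>2(d+1)$, $\zeta_\ell\notin K$, and both are potentially diagonalizable above $\ell$.*

Thorne states (a) for potentially crystalline representations, and we need the potentially semistable case. His proof uses that assumption for three facts: the dimension of the local lifting rings, the fact that the forms being patched give points of these rings, and the smoothness of the automorphic point. For semistable rings and Iwahori level above $\ell$, these are supplied by [Kis], [Car], and [Al, Thm. D] with [Car], respectively. Calegari [Cal] observed this extension, and [ADP, Thm. 3.6] writes it out when $\zeta_\ell\notin K$. The three facts are local and hold for every $\ell$.

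THEOREM 2.2.3 ([BLGGT, Thm. 4.4.1]). *Let $\tau$ be algebraic of degree $m$, let $\ell>2(m+1)$ and $\zeta_\ell\notin K$. Suppose that $r_\ell(\tau)$ is potentially diagonalizable and that $\bar r_\ell(\tau)$ is irreducible over $K(\zeta_\ell)$. Let $S$ be a finite set of places of $K^+$ split in $K$, containing the ramified places and those above $\ell$. Choose a lift of $\bar r_\ell(\tau)$ at one place over each $v\in S$, regular and potentially diagonalizable if $v\mid\ell$. Then there is an algebraic representation congruent to $\tau$, unramified outside $S$, and lying on the components of these lifts.*

THEOREM 2.2.4 ([LLLM, Thm. 7.3.2]). *There is a nonzero $P\in\mathbb Z[X_1,\dots,X_m]$ with the following property. Suppose $\ell>\mu_1>\dots>\mu_m\ge0$ and $P(\mu)\not\equiv0\pmod\ell$. Then, for any semisimple residual representation of $G_{\mathbb Q_\ell}$, the potentially crystalline lifting ring over Witt vectors, of weight zero and inertial type $\bigoplus\omega^{\mu_i}$, is a domain or zero. Here $\omega$ is the Teichmüller character.*

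**2.3.** *Base change and descent.* We use cyclic base change and automorphic induction [AC], and Ramakrishnan's descent criterion.

THEOREM 2.3.1 ([Ra, §3.6], [Kim, Appendix 1]). *Let $\{K_j\}$ be an infinite family of distinct quadratic extensions of $F$. Let $\Xi_j$ be isobaric over $K_j$, and suppose that $\Xi_i$ and $\Xi_j$ agree over $K_iK_j$ for all $i,j$. Then some isobaric $\Xi$ over $F$ has base change $\Xi_j$ for all but finitely many $j$.*

When nonunitary summands are present, one applies the criterion to each exponent separately.

## 3. Construction of $\boxtimes$

THEOREM M. *Let $F$ be totally real or CM, and let $\pi,\pi'$ be cuspidal representations of $\mathrm{GL}(n,\mathbb A_F)$ and $\mathrm{GL}(n',\mathbb A_F)$.*

Existence. *There is a unique isobaric representation $\pi\boxtimes\pi'$ of $\mathrm{GL}(nn',\mathbb A_F)$ which is unramified, with class $A_v(\pi)\otimes A_v(\pi')$, at every finite place where $\pi,\pi'$ are unramified. At every finite place $v$, and for every character $\chi$ of $F_v^*$,*

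$$\gamma(s,(\pi\boxtimes\pi')_v\otimes\chi)=\gamma(s,\pi_v\times\pi'_v\otimes\chi).\tag{$\gamma_v$}$$

The case $n=2$. *If $n=2$ and $n'$ is arbitrary, the summands of $\pi\boxtimes\pi'$ are unitary, and at every finite place*

$$L(s,(\pi\boxtimes\pi')_v)=L(s,\pi_v\times\pi'_v),\qquad \varepsilon(s,(\pi\boxtimes\pi')_v)=\varepsilon(s,\pi_v\times\pi'_v).$$

Existence is proved in this chapter, and the last assertion in §4.2.

### 3.1. Relevant objects and the strategy

Call a CM field $K$ *good* if $K^+\ne\mathbb Q$ and $K/K^+$ is unramified at all finite places.

Fix a weight $\lambda$ of odd degree $m$. Fix distinct finite places $\mathfrak a,\mathfrak q$ of $K^+$ split in $K$, and a supercuspidal representation $\varrho$ at one place above $\mathfrak a$. These data define a *family*. It consists of the algebraic representations of weight $\lambda$ that are unramified away from $\mathfrak a,\mathfrak q$ and are an unramified twist of $\varrho$ at the chosen place. Nothing is imposed at $\mathfrak q$. The family *avoids* a set of places if $\mathfrak a$ and $\mathfrak q$ lie outside it.

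THEOREM 3.1.1. *Let $K$ be good. Let $\tau$ be algebraic of odd prime degree $m$, with a supercuspidal component. Let $m'>m$ be prime, and let $\lambda$ be a weight of degree $m'$ whose gap exceeds the spread of $\tau$. Then there are families of weight $\lambda$, avoiding any given finite set, such that $\tau\boxtimes\tau'$ exists for every member $\tau'$.*

For the second statement, fix a nontrivial $c$-invariant character $\psi$ of $\mathbb A_K/K$ that is trivial on every $\mathcal O_w$. Fix also a finite $c$-stable set $S$ of finite places. A *candidate* of degree $N$ is a collection $\Pi=(\Pi_w)$ of $N$-dimensional Langlands parameters such that:

- for finite $w\notin S$, both $\psi_w$ and $\Pi_w$ are unramified, $|\det A_w(\Pi)|=1$, and the eigenvalues of $A_w(\Pi)$ are bounded by a fixed power of $\mathrm Nw$;
- for $w\in S$, $\Pi_w$ has no inertia invariants and has the same conductor exponent as $\Pi_{cw}$.

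THEOREM 3.1.2. *Let $\Pi$ be a candidate over a good field. There are a number $\kappa$ and a finite set $S'\supset S$ with the following property. Take a family of degree $2N+1$ and gap $\ge\kappa$ that avoids $S'$. Let $T$ consist of $S$ and the places above $\mathfrak a,\mathfrak q,\infty$. Suppose that, for every member $\tau$, the function $L^T(s,\Pi\times\tau)$ is entire of finite order and*

$$L^T(s,\Pi\times\tau)=\prod_{w\in T}\gamma(s,\Pi_w\times\tau_w)\cdot L^T(1-s,\Pi^\vee\times\tau^\vee).\tag{FE}$$

*Then some isobaric representation is unramified with class $A_w(\Pi)$ at every $w\notin T$.*

We prove Theorem 3.1.1 in §§3.3–3.4 and Theorem 3.1.2 in §§3.5–3.6. The two proofs are independent.

### 3.2. Local factors of a weak lifting

LEMMA 3.2.1. *Let $\Xi$ be isobaric with $A_v(\Xi)=A_v(\pi)\otimes A_v(\pi')$ almost everywhere. Put $e_v(s,\chi)=\gamma(s,\Xi_v\otimes\chi)/\gamma(s,\pi_v\times\pi'_v\otimes\chi)$. Then $e_v=1$ for finite $v$, and $\prod_{v\mid\infty}e_v(s,\chi_v)=1$ for all choices of the $\chi_v$.*

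*Proof.* Comparing central characters shows that the two parameters have the same determinant everywhere. Hence $e_v(s,\chi)=1$ for highly ramified $\chi$, by [DH]. The two functional equations give $\prod_ve_v(s,\mu_v)=1$ for every idele class character $\mu$.

Take $\mu$ highly ramified at all bad finite places. Its infinite component can be any unitary character that is trivial on a subgroup of finite index in the units, and such characters are dense. Continuity and analytic continuation give the archimedean assertion. Taking $\mu$ highly ramified at all bad places but one gives the rest. □

### 3.3. Large residual images

Call a finite subgroup of $\mathrm{GL}_m(\overline{\mathbb F}_\ell)$ *big* if it has a normal subgroup $\Delta$ conjugate to $\mathrm{SL}_m(k)$ or $\mathrm{SU}_m(k)$, with $k$ large enough for the adequacy theorem [ADP, Thm. 2.8]. The quotient by $\Delta$ is then abelian of order prime to $\ell$. Bigness of a Galois image survives solvable extensions.

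Call $a\in\mathbb F_t^m$ *$B$-free* if $\sum b_ia_i\ne0$ for all nonzero $b\in\mathbb Z^m$ with $\sum b_i=0$ and $|b_i|\le B$. The next argument follows [KLS].

LEMMA 3.3.1. *Given an odd prime $m$ and a prime $\ell$, there is a number $B$ with the following property. Let $\Gamma\subset\mathrm{GL}_m(\overline{\mathbb F}_\ell)$ be finite, irreducible and not monomial. Suppose some $g\in\Gamma$ has eigenvalues $\zeta^{a_i}$, where $\zeta$ has prime order $t>B$ and $a$ is $B$-free. Then $\Gamma$ is big.*

*Proof.* By [LP, Thm. 0.2] and irreducibility, there are normal subgroups $\Gamma_2\subset\Gamma_1$ such that $\Gamma_1$ has bounded index, $\Gamma_2$ is abelian, and $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $\ell$. Thus $g\in\Gamma_1$.

Since $m$ is prime, Clifford theory shows that $\Gamma_2$ is scalar, that $\Gamma_1$ is irreducible, and that there is a single simple factor. By Steinberg's theorems, its representation is a Frobenius twist of a restricted representation of a simple algebraic group. The weights of that representation are bounded in terms of $m$.

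If the rank were less than $m-1$, the $m$ weights would satisfy a bounded integral relation with $\sum b_i=0$. This contradicts freeness, so the algebraic group is $\mathrm{SL}_m$. Finally $k$ is large because $t$ divides $|\Delta|$. □

LEMMA 3.3.2. *Let $\bar r,\bar r'$ have odd prime dimensions $m<m'$, with $\bar r'$ big. Suppose either that $\bar r$ is big, or that $\ell>2(mm'+1)$ and $\bar r$ is irreducible over $K(\zeta_\ell)$. Then $(\bar r\otimes\bar r')(G_{K(\zeta_\ell)})$ is adequate.*

*Proof.* The simple quotient of $\Delta'$ has Sylow $\ell$-subgroups of nilpotency class $m'-1$, so it is not a section of $\mathrm{GL}_m(\overline{\mathbb F}_\ell)$. Hence the image of $(\bar r,\bar r')$ contains $1\times\Delta'$.

In the first case it contains $\Delta\times\Delta'$ with index prime to $\ell$, and [ADP, Prop. 2.9, Lemma 2.10] apply. In the second case the tensor product is irreducible, which suffices for such $\ell$ ([BLGGT, Prop. 2.1.2]). □

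LEMMA 3.3.3. *Let $\bar r$ be irreducible of odd prime dimension $m$. Suppose that, at some place unramified over $\ell$, it is the reduction of a crystalline representation with weights in an interval of length $<(\ell-1)/m$. Then $\bar r$ is irreducible over $K(\zeta_\ell)$.*

*Proof.* Otherwise $\bar r\simeq\bar r\otimes\bar\epsilon^{(\ell-1)/m}$. By Fontaine-Laffaille theory, the digits of the tame inertia characters lie in the given interval. The twist moves them out of it. □

### 3.4. Products of algebraic representations

We prove Theorem 3.1.1. Fix $\ell_0>2(mm'+1)$ so large that, for $\ell>\ell_0$, the weights $\lambda$, zero, and that of $\tau$ are in the Fontaine-Laffaille range and the range of Lemma 3.3.3.

A *link* is a congruence modulo a prime $\ell>\ell_0$, unramified in $K$, between algebraic representations of degree $m$ over an admissible extension not containing $\zeta_\ell$. We require both sides to be potentially diagonalizable, with reduction irreducible after adjoining $\zeta_\ell$.

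Choose an algebraic $\tau^\circ$ of degree $m$ and weight zero that has a supercuspidal component and is induced from a character of a cyclic admissible extension ([BLGGT, Lemma A.2.5]). In Steps 1 and 2 we modify $\tau$ and $\tau^\circ$ in parallel, over the same fields and modulo the same primes. Every condition is imposed on both.

*Step 1: Steinberg level at all small and ramified primes.* Take a large prime $p$ split in $K$. The supercuspidal component makes $\bar r_p(\tau)$ irreducible, and it stays so over $K(\zeta_p)$ by Lemma 3.3.3.

Choose an admissible $K_1$ disjoint from the field cut out by $\bar r_p(\tau)$ and $\bar\epsilon$. We ask that all places above $p$, or above a ramified place of $\tau$ or $\tau^\circ$, split over $K_1^+$, and that $\bar r_p(\tau)$ and $\bar\epsilon$ be trivial at them. Apply Theorem 2.2.3 with the lift $1\oplus\epsilon^{-1}\oplus\dots\oplus\epsilon^{1-m}$ above $p$. It links $\tau_{K_1}$ to some $\tau_1$ of weight zero which is Steinberg above the formerly ramified places and unramified elsewhere.

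Let $K_1^\sharp$ be the first layer of the cyclotomic $\mathbb Z_m$-extension of $K_1$. By (2.2.1), choose a large prime $p'$ split in $K_1$ such that $\bar r=\bar r_{p'}(\tau_1)$ is irreducible over $K_1^\sharp(\zeta_{p'})$. Let $M/K_1$ be the extension cut out by $\bar r$, $\bar r^\circ$ and $\bar\epsilon$, and let $d$ be the part of $2[M:K_1]$ prime to $p'$. Let $\Sigma_1$ consist of the primes that are $\le\ell_0$, divide $d$, ramify in $K_1$, or lie below a ramified place of $\tau_1$.

Choose an admissible $K_2/K_1$, split at $p'$ and disjoint from $MK_1^\sharp$, whose places above $\Sigma_1$ split over $K_2^+$ and split completely in $K_2M$. Let $\Sigma$ be $\Sigma_1$ together with the primes ramified in $K_2$. Form $K'$ from $K_2$ by adjoining high layers of the cyclotomic $\mathbb Z_\ell$-extensions for all $\ell\mid d$.

Then $K'/\mathbb Q$ is unramified outside $\Sigma$, and the residue degrees above $\Sigma\setminus\Sigma_1$ are multiplied by multiples of $d$. So every place above $\Sigma$ splits over $K'^+$ and has norm $\equiv1\pmod{p'}$, and $\bar r$ is unramified there with unipotent Frobenius. Such a local representation has a Steinberg lift. Indeed, lift Frobenius to a triangular matrix whose diagonal entries are consecutive powers of the norm, and take a highly divisible monodromy operator.

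Every subextension of degree $m$ of the abelian extension $K'(\zeta_{p'})/K_2$ lies in $K_2K_1^\sharp(\zeta_{p'})$. So $\bar r$ stays irreducible over $K'(\zeta_{p'})$. Theorem 2.2.3 now links $(\tau_1)_{K'}$ to some $\tau_2$ of weight zero which is Steinberg at every place above $\Sigma$ and unramified elsewhere.

*Step 2: auxiliary types.* Let $H/K'^+$ be the unitary group of a division algebra of degree $m$ over $K'$. We take it compact at infinity, quasi-split outside $\Sigma$, and equal to the multiplicative group of a local division algebra at each place above $\Sigma$. It exists because $m$ is odd ([CHT, §3.3]). Let $\mathcal U$ be maximal compact in $H(\mathbb A_f)$ and hyperspecial outside $\Sigma$.

Fix a nonempty finite set $\mathcal P$ of split places outside $\Sigma$ that generates the class group of $\mathrm U(1)$. Let $\Omega$ be the union of $\mathcal U$ and the double cosets of the elementary Hecke operators at $\mathcal P$ and their inverses. Let $g_j$ represent $H(K'^+)\backslash H(\mathbb A_f)/\mathcal U$. Let $\mathcal E$ be the finite set consisting of:

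- the extensions of $K'$ of degree $m$ unramified outside $\Sigma$;
- the fields $K'(\gamma)$, for noncentral rational $\gamma\in\bigcup_jg_j\Omega\Omega^{-1}g_j^{-1}$.

Choose $\Sigma$-units $\varpi_1,\varpi_2\in K'$ such that $\varpi_1,\varpi_2,\varpi_1^c,\varpi_2^c$ are multiplicatively independent. Let $h$ be the class number of $K'$. Let $\mathcal A$ be the finite set of algebraic numbers

$$\zeta\prod_{\ell\in\Sigma}\ell^{k_\ell}\prod_{\iota:K'\to\overline{\mathbb Q}}\iota(\varpi_i)^{k_\iota},\qquad \zeta^{mh}=1,\quad i=1,2.$$

Here the exponents are bounded by a constant, depending only on $K',\Sigma,m$ and the $\varpi_i$, that is large enough for the proof of Lemma 3.4.1. Choose $b\ge1$ such that $\beta^b\notin\mathcal A$ whenever $\beta\in\mathcal A$ is not a root of unity.

Now take a large prime $t$, split in $K'$, at which (2.2.1) holds for $\tau_2$. Let $P_0$ be the leading homogeneous part of $P$. Choose $a'\in\mathbb F_t^m$ such that $P_0$ vanishes at no permutation of $a'$, and such that $a'$ is $B$-free, with $B\ge m$ as in Lemma 3.3.1 for all $\ell\in\Sigma$. This excludes boundedly many hypersurfaces, so it is possible for large $t$. Subtract the mean of $a'$ to get $a$ with $\sum a_i=0$.

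At a place $v$ of degree one with $\mathrm Nv\equiv1\pmod t$, *the type* means $\bigoplus\theta_v^{a_i}$, where $\theta_v$ is a character of $\mathcal O_v^*$ of order $t$. At $cv$ it means the dual. By Chebotarev, choose such places with distinct large residue characteristics:

- a place $v_0$ at which $\varpi_1$ is not a $t$-th power, while $\varpi_2\varpi_1^{-b}$, $\varpi_1^c$ and $\varpi_2^c$ are;
- for each $E\in\mathcal E$, a place $v_E$ that does not split completely in $E$, and at which all four units are $t$-th powers.

An unramified representation modulo $t$ has a lift of this type. To see this, lift Frobenius to a matrix with distinct eigenvalues whose differences have very small valuation, and let inertia act by a polynomial in it. So Theorem 2.2.3 adds these types to $\tau_2$ by a link modulo $t$.

Repeat this with a larger prime $t'$ and a single place $v_0'$ satisfying the conditions imposed on $v_0$. We arrive at representations $\tau_3$ and $\tau_3^\circ$.

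Every Galois conjugate of one of these types has a twist to which Theorem 2.2.4 applies at $\ell=\mathrm Nv$. Indeed, the twist has $\mu_i=(\ell-1)b_i/t$, where $b_i\in[0,t)$ are the residues of a nonzero multiple of $a'$, put in decreasing order. Then $P(\mu)\equiv P(-b_1/t,\dots,-b_m/t)\pmod\ell$. This rational number is nonzero because $P_0(b_1,\dots,b_m)\not\equiv0\pmod t$. Hence it is nonzero modulo large $\ell$.

Let $\mathcal S$ be the finite set of algebraic representations over $K'$ of weight zero that are Steinberg above $\Sigma$, have the chosen types, and are unramified elsewhere. It contains $\tau_3$ and $\tau_3^\circ$.

LEMMA 3.4.1. *For $\sigma\in\mathcal S$ and every $\ell$, the representation $\bar r_\ell(\sigma)$ is irreducible over $K'(\zeta_\ell)$. It is big if $\ell\in\Sigma$.*

*Proof.* Suppose there is a constituent of dimension $d$ with $0<d<m$. View its determinant $\chi$ as an idele class character. The central character of $\sigma$ is everywhere unramified, so its order divides $h$. Locally $\chi$ has the following form, with bounded exponents.

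- Above $\Sigma$, it is a power of $\bar\epsilon$ times an unramified character of order dividing $mh$. This includes places above $\ell$, because Steinberg representations of weight zero are ordinary.
- At a type place, it is given on units by a product of $d$ of the $m$ type characters. If the place divides $\ell$, there is in addition a power of $\bar\epsilon$ ([EGH, §3.3]).
- At the other places above $\ell$, it is given on units by a product of powers of embeddings, by Fontaine-Laffaille theory.
- Elsewhere it is unramified.

The relations $\chi(\varpi_i)=1$ therefore give $\beta_1,\beta_2\in\mathcal A$ with $\beta_1\equiv\zeta$ and $\beta_2\equiv\zeta^b$. Here $\zeta$ is the contribution of $v_0$ and $v_0'$, and it has exact order $tt'$ by freeness.

Either $\beta_1$ is a root of unity, or our prime divides the nonzero number $\beta_1^b-\beta_2$. In both cases the reduction of $\beta_1$ has order bounded in terms of $\mathcal A$ and $b$. But this order is divisible by $t$ or $t'$, which were chosen larger. So $\bar r_\ell(\sigma)$ is irreducible.

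If $\ell\notin\Sigma$, some place above $\ell$ is not a type place, and Lemma 3.3.3 applies.

Let $\ell\in\Sigma$, and suppose that the representation is induced from a field $E$ of degree $m$. Since $t,t'>m$, the field $E$ is unramified at the type places, so $E\in\mathcal E$. Inertia at $v_E$ acts on the $m$ lines by distinct characters, each fixed by Frobenius. Hence $v_E$ splits completely in $E$, contrary to its choice. Lemma 3.3.1 now shows that the image is big. □

*Step 3: connectedness.*

LEMMA 3.4.2. *Any two members of $\mathcal S$ are joined by a chain of congruences within $\mathcal S$.*

*Proof.* Let $\mathcal U_0\subset\mathcal U$ be Iwahori at the type places. The types define a character $\theta$ of $\mathcal U_0$ that is trivial on scalars. Let $\mathcal O$ be the ring of integers of a large number field. Let $\mathcal M$ be the module of $\theta$-equivariant $\mathcal O$-valued functions on $H(K'^+)\backslash H(\mathbb A_f)$.

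By base change and descent for $H$ ([CHT, §§3.3, 4.4], [HL]), the eigensystems of the Hecke algebra $\mathbb T$ on $\mathcal M$ are those of $\mathcal S$. The types exclude one-dimensional representations.

Put $\mathcal X=H(K'^+)\backslash H(\mathbb A_f)/\mathcal U_0$. Suppose $x\omega_1=\gamma x\omega_2u$, with $x\in g_j\mathcal U$, $\gamma$ rational, $u\in\mathcal U_0$, and $\omega_i\in\Omega$ supported at $\mathcal P$. Then $\gamma\in g_j\Omega\Omega^{-1}g_j^{-1}$, and its characteristic polynomial splits modulo every $v_E$. By the choice of these places, $\gamma$ is central, so $\theta(u)=1$.

This has two consequences. First, $\mathcal M$ has a basis $\{\delta_x\}_{x\in\mathcal X}$ of functions supported on single double cosets. Second, no cancellation occurs in the matrix entries of the elementary Hecke operators at $\mathcal P$.

A connected component of $\operatorname{Spec}\mathbb T$ gives an idempotent $e\in\mathbb T$. Under each complex embedding of $\mathcal O$, the $\delta_x$ are orthogonal and the Hecke operators are normal. So $e$ is an orthogonal projection. Each diagonal entry of $e$ is therefore an algebraic integer whose conjugates all lie in $[0,1]$, and so it is $0$ or $1$. Thus $e$ is multiplication by the characteristic function of a subset of $\mathcal X$.

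Since $e$ commutes with the Hecke operators and there is no cancellation, the preimage of this subset in $H(\mathbb A_f)$ is stable under $H(K'^+_v)$ for $v\in\mathcal P$. By strong approximation it is all of $H(\mathbb A_f)$. So $e=1$. □

*Step 4: the family.* Fix a chain from $\tau_3$ to $\tau_3^\circ$. Let $\mathcal L$ be the finite set of primes that occur in it or in the links. Choose $\mathfrak q$ away from $\mathcal L$, and then a large prime $t_0\equiv1\pmod{m'}$.

Choose $\mathfrak a$ away from $\mathcal L$ with norm of order $m'$ modulo $t_0$. We ask that it split completely in $K$ and in every extension of $K$ of degree $m'$ unramified outside $\mathcal L$ and $\mathfrak q$. Let $\varrho$ be induced from a tame character of order $t_0$ of the unramified extension of degree $m'$.

Let $\tau'$ be a member of this family, or a Galois conjugate of one, and let $\ell\in\mathcal L$. Then $\bar r_\ell(\tau')$ is irreducible at $\mathfrak a$. It is not monomial, because $\mathfrak a$ would split in the inducing field. The inertia exponents at $\mathfrak a$ are proportional to the $m'$-th roots of unity modulo $t_0$. They are $B$-free for large $t_0$, since a nonzero cyclotomic integer with bounded coefficients has bounded norm. So $\bar r_\ell(\tau')$ is big.

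Call $\sigma$ *productive* if $r(\sigma)\otimes r(\tau')$ is automorphic for all such $\tau'$. This property is invariant under Galois conjugation of $\sigma$. It holds for $\tau^\circ$, by base change and automorphic induction.

All tensor products along our chain are regular, by the assumption on the gap. Their residual images are adequate, by Lemmas 3.3.2 and 3.4.1. Theorem 2.2.2(b) therefore carries productivity across each link.

For a congruence within $\mathcal S$, we check the hypothesis of Theorem 2.2.2(a) place by place.

- Away from $\ell$, the two representations become either unramified or isomorphic over a finite extension.
- At a Fontaine-Laffaille place, the lifting ring is smooth.
- At a type place above $\ell$, choose lattices with semisimple reduction. By Theorem 2.2.4, the geometric components are conjugate under $\mathrm{Gal}(\overline{\mathbb Q}_\ell/\mathbb Q_\ell^{\rm nr})$. So we may replace one form by a Galois conjugate to put both on one component. There is only one conjugate pair of such places, and the replacement does not affect the other cases.
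- At a Steinberg place above $\ell$, both representations become triangular with diagonal $1,\epsilon^{-1},\dots,\epsilon^{1-m}$. Such triangular representations are semistable. They form an affine space, because $H^2(\overline{\mathbb Q}_\ell(j))=0$ for $j\ge2$. Join the two points by a line, and conjugate by a diagonal matrix that makes a disc containing them integral with trivial reduction. They then lie on one component.

Hence $\tau_3$ is productive. Returning along the links and descending the admissible extensions, we find that $\tau$ is productive. □

### 3.5. Averaging the functional equations

We begin the proof of Theorem 3.1.2. Fix a finite place $\mathfrak p\notin S$ of large norm. Let $S'$ contain $S$, $\mathfrak p$, $c\mathfrak p$ and the places above $2$.

Let $A$ be a large number, to be chosen in §3.6. Below, $C$ denotes various constants that depend only on $K$, $\Pi$ and $\mathfrak p$. *They do not depend on $A$ or on the family*, although implied constants may.

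Let $G/K^+$ be the unitary group of the antidiagonal form on $K^{2N+1}$. Let $L_0=K^N$ be the span of the first $N$ basis vectors, and let $e_0$ be the middle one. The stabilizer $Q$ of $L_0$ has Levi factor $\mathrm{GL}_N(K)\times\mathrm U(1)$ and modulus $\delta$. For $u$ in its unipotent radical, write $ue_0=e_0+x(u)$ with $x(u)\in L_0$.

Let $\mathcal N\subset\mathrm{GL}_N$ and $\mathcal N_G\subset G$ be the upper unipotent groups. Write $e_N$ for the row $(0,\dots,0,1)$. Extend the usual generic character of $\mathcal N$ to $\mathcal N_G$ by $\psi_G(u)=\psi(e_Nx(u))$.

*The test function.* We choose $f=\otimes f_v$ on $G(\mathbb A)$ as follows.

- At infinity, take a coefficient of the generic discrete series of weight $\lambda$, formed from vectors finite under a maximal compact subgroup. If $\kappa$ is large, then $f_\infty(g)\ll\|g\|^{-A-C}$ ([Mi]).
- At $\mathfrak a$, take a coefficient of $\varrho^\vee$, cut off to unit determinant. Here and at infinity we arrange that $\int f_v(n^{-1})\psi_G(n)\,dn\ne0$. This is possible by genericity ([Wa, Ch. 15]).
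- At $\mathfrak q$, let $z=\mathrm{diag}(\varpi1_N,1,\varpi^{-1}1_N)$, with $\varpi$ a uniformizer. Fix a large integer $\rho_0$, let $\rho>\rho_0$, and put $R=\mathrm N\mathfrak q^\rho$. Let $J\subset\mathrm{GL}_{2N+1}(\mathcal O_{\mathfrak q})$ consist of the $k$ whose middle row and column vanish modulo $\varpi^\rho$ off the diagonal, and whose middle entry $k_0$ is $1$ modulo $\varpi^{\rho_0}$. Put $f_{\mathfrak q}(z^{-\rho}kz^\rho)=\chi_0(\det k)\,\omega(k_0)$ for $k\in J$, and $f_{\mathfrak q}=0$ elsewhere. Here $\chi_0$ is fixed with conductor exponent $1$, and $\omega$ has conductor exponent $2\rho$.
- At the other places, take the characteristic function of $G(\mathcal O_v)$.

The kernel $K_f(g',g)=\sum_\gamma f(g'^{-1}\gamma g)$ is a finite sum of products of cusp forms. The base changes of the representations that occur belong to the family ([Lab, Cor. 5.3], [Mok]).

LEMMA 3.5.1. *For these representations, the factor in* (FE) *equals $c_\rho R^{4N(1/2-s)}\gamma(s)$. Here $|c_\rho|=1$, the number $c_\rho$ is independent of $\tau$, and $\gamma(s)$ is independent of $\tau$ and $\rho$.*

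*Proof.* The archimedean factors depend only on $\lambda$. At the places of $S$ and above $\mathfrak a$, the $L$-factors are trivial. The dependence of the $\varepsilon$-factors on $\tau$ cancels between $w$ and $cw$, and it is absent when $w=cw$.

At $\mathfrak q$, the group $J$ is conjugate to a subgroup of the mirabolic congruence group of level $\varpi^{2\rho}$, with cosets represented by scalars. After removing the twist by $\chi_0$, we therefore have a generic representation of conductor exponent $\le2\rho$ ([JPSS]) whose central character has conductor exponent $2\rho$.

Some irreducible summand of its parameter has slope $\ge2\rho-1$. This summand must be a character, and the remaining summands must be unramified. So $\tau$ has trivial $L$-factor and conductor exponent $2\rho+2N$ at both places above $\mathfrak q$. The product of the two $\varepsilon$-factors depends on $\tau$ only through the value at $-1$ of the central character at $\mathfrak q$. That value is fixed by the product formula. □

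Let $W_\Pi$ be the spherical Whittaker function of $\Pi$ outside $T$. Let $W$ be the $\psi_G^{-1}$-Whittaker function of one of our cusp forms. The Casselman-Shalika formula gives ([BAS])

$$W(1)\,L^T(s,\Pi\times\tau)=\Bigl(\sum_{k\ge1}a_kk^{-2s}\Bigr)\int_{\mathcal N\backslash\mathrm{GL}_N(\mathbb A_K^T)}W(h_1)W_\Pi(h_1)\delta(h_1)^{-1/2}|\det h_1|^s\,dh_1.$$

The Dirichlet series is an Asai $L$-function of $\Pi$. We use only that it is independent of $\tau$, that $a_1=1$, and that $a_k\ll k^C$. Since $\tau^\vee\simeq\tau^c$, the dual $L$-function has the same expression with $\Pi^{c\vee}$ in place of $\Pi$.

Take a smooth function $V$ supported near $1$, with $V(1)\ne0$, and put $V_1(y)=\sum a_kV(k^2y)$. Write $y_1=|\det h_1|^{-1}$, and define

$$\Theta(g)=\int W_\Pi(h_1)\delta(h_1)^{-1/2}V_1(y_1/X)\int_{\mathcal N_G(K^+)\backslash\mathcal N_G(\mathbb A)}K_f(nh_1,g)\psi_G(n)\,dn\,dh_1.$$

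Apply Mellin inversion to each of the finitely many cusp forms, shift the contour, and use (FE). The shift is justified by Phragmén-Lindelöf. We obtain

$$\Theta(g)=c_\rho XR^{-2N}\,\Theta^*(g).\tag{3.5.2}$$

Here $\Theta^*$ is formed with $\Pi^{c\vee}$ and the weight $V_2(y_1X/R^{4N})$. The function $V_2$ is independent of $\rho$ and $X$, and it decreases rapidly at infinity. Both $V_1$ and $V_2$ are $O(y^{-C})$ near $0$.

In both integrals we may take $h_1$ diagonal, dominant and integral, so that $\|h_1\|\le y_1^C$. The number of $\gamma$ for which $k=h_1^{-1}n^{-1}\gamma g$ lies in the support of $f$ and has $\|k_\infty\|\le Z$ is $O((ZRy_1\|g\|)^C)$. So all sums and integrals converge absolutely, with polynomial bounds.

*The contribution of $Q$.* Take $g=uh$, with $h\in\mathrm{GL}_N(\mathbb A_K)$ and $x=x(u)$, and set $X=|\det h|^{-1}$. For $\gamma\in Q(K^+)$, the support of $f$ confines the $\mathrm U(1)$-component of $\gamma$ to a fixed finite set. If $\rho_0$ is large, this component must be $1$. Unfolding shows that these $\gamma$ contribute to $\Theta(g)$ a constant multiple of $\delta(h)^{1/2}D(h;x)$, where

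$$D(h;x)=\sum_{0\ne\xi\in K^N}U(h;\xi)\,\mathbf 1^T(\xi h)\,\psi(\xi x),\qquad U(h;\xi)=\sum_{\substack{\gamma\in\mathcal N(K)\backslash\mathrm{GL}_N(K)\\ e_N\gamma=\xi}}\mathbf W(\gamma h).$$

Here $\xi$ is a row, $\mathbf 1^T$ tests integrality outside $T$, and $\mathbf W=W_\Pi\otimes W_T$, with

$$W_T(h)=\text{const}\cdot\delta(h)^{-1/2}V_1(|\det h|)\int f_T(n^{-1}h)\psi_G(n)\,dn.$$

At $\mathfrak q$, the last integral depends on $\rho$ only through a volume of size $R^{O(1)}$. We normalize so that $\mathbf W(1)=1$. Then *$\mathbf W$ and $D$ do not depend on $\rho$*. Also $D(h;x)\ll\|h\|^C$, and $D(\gamma h;\gamma x+b)=D(h;x)$ for $\gamma\in\mathrm{GL}_N(K)$ and $b\in K^N$.

View $z$ as a central element of $\mathrm{GL}_N(K_{\mathfrak q})$. Consider

$$h=h^\flat z^\rho,\qquad R=\mathrm N\mathfrak q^\rho,\qquad \|h^\flat\|,\ \|x\|\le Y\le R^{1/C},\tag{3.5.3}$$

with $Y$ large. Call a quantity *negligible* if it is $O(R^CY^{-A})$. Let $(P_j)$ be the following statement.

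$(P_j)$ *Under* (3.5.3), *$D(h;x)$ is negligible unless $x_{\mathfrak q}$ lies within $Y^C/R$ of a rational affine subspace of dimension $\le j$ and height $\le Y^C$.*

PROPOSITION 3.5.4. *$(P_{N-1})$ holds.*

*Proof.* For a rational subspace $L$ with basis $l_i$, put

$$\mathrm{vol}_g(L)=\prod_w\bigl|g_w^{-1}(l_1\wedge l_2\wedge\cdots)\bigr|_w.$$

We use Hermitian norms at infinity and maximum norms elsewhere.

In (3.5.2), the terms with $\|k_\infty\|>Y$ are negligible. So are the terms of $\Theta^*$ with $y_1X/R^{4N}>Y$. For a remaining term, put $L=\gamma^{-1}L_0$, $g^\flat=gz^{-\rho}$ and $k'=z^\rho kz^{-\rho}$. Then $\gamma g^\flat=nh_1z^{-\rho}k'$ and $k'_{\mathfrak q}\in J$. Hence

$$\mathrm{vol}_{g^\flat}(L)\ll y_1R^{-2N}Y^{C_0},\qquad \mathrm{vol}_{g^\flat}(L_0)=XR^{-2N},$$

for a constant $C_0$ depending only on $N$.

Since $D$ is independent of the level, we may change $R$ by a factor $Y^{O(1)}$ so that $XR^{-2N}\asymp Y^{C_0+1}$. The remaining terms of $\Theta^*$ then have $\mathrm{vol}_{g^\flat}(L)\ll1$, so $L\ne L_0$ for them. Therefore, if $D(h;x)$ is not negligible, some remaining term on one side has $L\ne L_0$.

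We may choose $\|u\|\le Y^C$. Then this $L$ has a basis of height $\le Y^C$. For a basis vector $l$, write $(g^\flat)^{-1}l=k'^{-1}l'$ at $\mathfrak q$, with $l'\in L_0\otimes K_{\mathfrak q}$. By the definition of $J$,

$$|\langle e_0+x,l\rangle|_{\mathfrak q}=|\langle k'e_0,l'\rangle|_{\mathfrak q}\le Y^C/R.$$

Both $L$ and $L_0$ are maximal isotropic, so some $l$ is not orthogonal to $L_0$. This gives the required affine hyperplane. □

### 3.6. Proof of the converse theorem

For a rational subspace $B\subset K^N$ of dimension $d$, put

$$\nu_h(B)=\log\bigl(\mathrm{vol}_h(B)\,|\det h|^{d/N}\bigr).$$

Let $\mathcal K_M$ be the set of $h$ such that $\nu_h(B)+Md(N-d)\ge0$ for all $B$. Every $h$ lies in $\mathcal K_M$ for some $M=O(1+\log\|h\|)$. Conversely, by reduction theory, an element of $\mathcal K_M$ has a representative of height $O(e^{CM})$ modulo $\mathrm{GL}_N(K)$ and the center. The use of concave weights is a device from [EM].

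LEMMA 3.6.1. *Let $M$ be large, $h\in\mathcal K_M$, $0\ne B\ne K^N$ and $k\ge1$. There is an identity $W_\Pi(\cdot)=\sum_ic_iW_\Pi(\cdot\,g_i)$, with $g_i\in\mathrm{GL}_N(K_{\mathfrak p})$, such that*

$$\sum|c_i|\le C^k,\qquad\|g_i\|\le C^k,\qquad hg_i\in\mathcal K_M,\qquad\nu_{hg_i}(B)\ge\nu_h(B)+k.$$

*Proof.* It suffices to treat $k=1$ and iterate. Let $I$ be the upper Iwahori subgroup at $\mathfrak p$. Let $t$ be diagonal of determinant $1$, with strictly increasing valuations. The operator $[ItI]$ is invertible on the Iwahori-fixed vectors of the admissible representation generated by $W_\Pi$. Its characteristic polynomial therefore expresses $W_\Pi$ through translates by finitely many elements $it^j$, with $i\in I$ and $j\ge1$. Since $W_\Pi$ is spherical, we may use the elements $k_0it^j$ instead, for any $k_0\in\mathrm{GL}_N(\mathcal O_{\mathfrak p})$.

Suppose that the last Plücker coordinate of $k_0^{-1}h^{-1}B'$ has maximal $\mathfrak p$-adic size. Then each of these translations raises $\nu(B')$ by at least $\log\mathrm N\mathfrak p$. As $\mathrm N\mathfrak p$ is large, one $k_0$ achieves this for any $N$ given proper nonzero subspaces. For every subspace, $\nu$ changes by at most a constant $s_0$.

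Call $B'$ *critical* if $\nu_h(B')+Md(N-d)\le s_0$. The function $\nu_h$ is submodular, and $d(N-d)$ is strictly concave. If two critical subspaces were not nested, the corresponding quantities for their sum and intersection would total at most $2s_0-2M<0$. This is impossible for $h\in\mathcal K_M$. So there are at most $N-1$ proper nonzero critical subspaces. Choose $k_0$ for these and for $B$. □

Put $\Phi(h;y)=|\det h|\,D(h;hy)$. It is left $\mathrm{GL}_N(K)$-invariant in $h$. Let $w\notin T$, and let $g\in\mathrm{GL}_N(K_w)$ have integral entries. Orthogonality of characters gives

$$|\det h|\sum_\xi U(hg;\xi)\,\mathbf 1^T(\xi h)\,\psi(\xi hy)=\sum_{y'\in g^{-1}\mathcal O_w^N/\mathcal O_w^N}\Phi(hg;\,g^{-1}y+y').\tag{3.6.2}$$

For $g=\varpi_w^k$, the left side is $\omega_w^k\Phi(h;y)$, where $\omega_w=\det A_w(\Pi)$.

PROPOSITION 3.6.3. *$(P_0)$ holds.*

*Proof.* We show that $(P_j)$ implies $(P_{j-1})$ for $0<j<N$. Suppose $D(h;x)$ is not negligible, and let $\mathbf B$ be the subspace given by $(P_j)$. We may assume that it has dimension $j$. Let $B$ be its direction.

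Apply Lemma 3.6.1 with $M=C\log Y$ and $k=\lceil C_1\log Y\rceil$. Scale the $g_i$ so that they are integral, and use (3.6.2). We find that some $D(hg_i;x')$ is not negligible, where $x'$ differs from $x$ only at $\mathfrak p$.

A rational affine transformation of height $Y^{O(C_1)}$ brings $(hg_i,x')$ into the range (3.5.3), with $Y$ replaced by $Y^{C_2}$ and $R$ changed by a factor $Y^{O(C_1)}$. The constant $C_2$ is independent of $C_1$, because $hg_i\in\mathcal K_M$.

Apply $(P_j)$ there and transform back. We get a second subspace $\mathbf B'$ of dimension $\le j$ and height $Y^{O(C_1)}$, lying within $Y^{O(C_1)}/R$ of $x_{\mathfrak q}$. Its direction satisfies $\nu_{hg_i}(B')\le C_3\log Y$, with $C_3$ independent of $C_1$. For large $C_1$ we therefore have $B'\ne B$.

If $\mathbf B$ and $\mathbf B'$ were disjoint, a combination of their equations would give a nonzero element of $K$ of height $Y^{O(1)}$ and $\mathfrak q$-adic size at most $Y^{O(1)}/R$. The product formula forbids this. By Cramer's rule, $x_{\mathfrak q}$ is within $Y^{O(1)}/R$ of $\mathbf B\cap\mathbf B'$. This subspace has dimension $<j$ and height $Y^{O(1)}$. □

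Thus $D(h;x)$ is negligible unless $x\in K^N+hy'$ with $\|y'\|\le Y^C$. If $\|y\|\le R$ and $h(y-y')\in K^N$, the product formula forces $y=y'$. Hence

$$\Phi(h;y)\ \text{is negligible for}\ \ Y^C<\|y\|\le R.\tag{3.6.4}$$

We claim that also

$$\Phi(h;y)\ \text{is negligible if}\ \|y\|\le R\ \text{and}\ y_w\notin\mathcal O_w^N\ \text{for some}\ w\notin T.\tag{3.6.5}$$

To see this, we may assume $\|y\|\le Y^C$, so that $\mathrm Nw\le Y^C$. Use (3.6.2) with $g=\varpi_w^k$, where $Y^{2C}<\mathrm Nw^k\le Y^{3C}$. Modulo $K^*$, this scalar is a power of $z$ times a bounded idele. Every term on the right is then covered by (3.6.4).

Now set $Y=R^c$ with $c>0$ small. Choose $A$, and hence $\kappa$, so that negligible quantities are $O(R^{-2N-1})$.

Let $y$ be supported at $T$. By (3.6.5), for fixed $g$ only the term $y'=0$ matters in (3.6.2). Taking $g=\varpi_{\mathfrak p}$, we see that

$$E_y(h)=\lim_{k\to\infty}\omega_{\mathfrak p}^{-k}\,\Phi(h\varpi_{\mathfrak p}^k;y)$$

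converges geometrically and locally uniformly. The estimate applies as soon as $\mathrm N\mathfrak p^k$ exceeds a fixed power of $\|h\|\,\|y\|$. So $E_y$ is a continuous function of moderate growth on $\mathrm{GL}_N(K)\backslash\mathrm{GL}_N(\mathbb A_K)$. Sum (3.6.2) over the cosets of a Hecke operator at $w\notin T$ and pass to the limit. This shows that $E_y$ has the Hecke eigenvalues of $\Pi$.

*Some $E_y$ is nonzero.* Take $h=n\varpi_{\mathfrak p}^k$, with $n$ in a compact subset of $\mathcal N(\mathbb A_K)$. Then $E_y(h)-\Phi(h;y)$ is negligible, uniformly for $\|y\|\le Y^C$. If all $E_y$ vanished, then $(P_0)$ and (3.6.5) would give $D(h;x)=O(R^{-1})$ for every $x$. The same bound would hold for the Fourier coefficient $U(h;e_N)$. But the Whittaker coefficient of $U(\,\cdot\,;e_N)$ is $\mathbf W$ ([CoPS, §6]), and $|\mathbf W(\varpi_{\mathfrak p}^k)|=1$. Letting $k\to\infty$ gives a contradiction.

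Finally, take a minimal standard parabolic subgroup along which a nonzero $E_y$ has a nonzero constant term. That term is cuspidal on the Levi factor. Pair a suitable translate of it with a cusp form in some $\kappa_1^\vee\otimes\dots\otimes\kappa_r^\vee$, unramified outside $T$. This gives a nonzero continuous function on the real split center $\mathbb R^r$.

The Hecke relations at $w\notin T$ say that, on the span of its translates,

$$\prod_i\det\bigl(X-t_{i,w}A_w(\kappa_i)\bigr)=\det\bigl(X-A_w(\Pi)\bigr).$$

Here $t_{i,w}$ is translation by a fixed multiple of $\log\mathrm Nw$ in the $i$-th coordinate. So each $t_{i,w}$ satisfies a polynomial equation. Using two places of different residue characteristics, and continuity, we see that the span of the translates is finite-dimensional. It therefore contains an exponential function. The exponents give the required isobaric sum of twists of the $\kappa_i$. This proves Theorem 3.1.2. □

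### 3.7. Modularity in the good case

PROPOSITION 3.7.1. *Let $\pi$ be cuspidal over a good field. Suppose that in every large prime degree there are families of arbitrarily large gap, avoiding any given finite set, such that $\tau\boxtimes\pi$ exists for all members $\tau$. Then $\pi\boxtimes\pi'$ exists for every cuspidal $\pi'$.*

*Proof.* Choose $k\ge0$ such that $2N+1$ is a large prime, where $N=nn'+k$. Let $S$ be nonempty and $c$-stable, and let it contain the ramified places of $\pi$, $\pi'$ and $\psi$. Take a unitary idele class character $\eta$ that is unramified outside $S$ and has very large conductor exponents on $S$, equal at conjugate places. For $\mu=|\cdot|^{it}$, the parameters

$$\Pi_w=\bigl((\pi_w\otimes\pi'_w)\oplus\mu_w^{\oplus k}\bigr)\otimes\eta_w$$

form a candidate. Choose a family as in Theorem 3.1.2, and put $\Xi=\tau\boxtimes\pi$. Then

$$L^T(s,\Pi\times\tau)=L^T(s,\Xi\times\pi'\eta)\,L^T(s,\tau\otimes\mu\eta)^k.$$

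We check that the functional equation of the right side is (FE). Above $\mathfrak a$, $\mathfrak q$ and $\infty$, the parameter of $\pi'\eta$ is a sum of characters, so Lemma 3.2.1 applies.

At $w\in S$ the representation $\tau_w$ is unramified. Lemma 3.2.1 then bounds the conductor of $\Xi_w$ independently of $\tau$. By [DH], a single sufficiently ramified $\eta$ gives the expected $\gamma$-factor for all $\tau$.

The same bound shows that no summand of $\Xi$ is an unramified twist of $(\pi'\eta)^\vee$. So the right side is entire, and it has finite order.

Theorem 3.1.2 now gives an isobaric $\Xi_\mu$ that matches $(\pi\otimes\pi')\oplus\mu^{\oplus k}$ outside $T$. For $\mu'\ne\mu$ we have $\Xi_\mu\boxplus\mu'^{\boxplus k}\simeq\Xi_{\mu'}\boxplus\mu^{\boxplus k}$. So $\mu^{\boxplus k}$ is a summand of $\Xi_\mu$, and its complement matches $\pi\otimes\pi'$ outside $T$.

By varying $\psi$, $S$ and the family, we can omit from $T$ any given conjugate pair of places at which $\pi$ and $\pi'$ are unramified. The isobaric representation does not depend on these choices.

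It remains to treat an unramified place $w$ whose conjugate is ramified. For this we use the statement just proved over a larger field. That statement, for conjugate pairs, is all that the argument above requires of $\Xi$, since $T$ is $c$-stable. We complete the proof in the next paragraph.

Let $\tau$ belong to a family of odd prime degree over any good field. By Theorem 3.1.1, the hypothesis of the proposition holds for $\tau$. So $\tau\otimes\pi$ has an isobaric match at all unramified conjugate pairs, for every cuspidal $\pi$. A second application gives the same for every $\pi\otimes\pi'$, over every good field.

Now let $w$ be as above, and let $\Xi'$ be the match of $\pi\otimes\pi'$. Apply the argument with $w$ and $cw$ removed from $S$, and with $\eta$ unramified at $w$ but highly ramified at $cw$. Every $\tau$ in the family is unramified at both places. The Euler factor at $cw$ is $1$, which corresponds to setting all Satake parameters there equal to zero. The $\varepsilon$-factor at $cw$ is a constant exponential times a fixed power of the central character of $\tau$ at a uniformizer.

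The proof of Theorem 3.1.2 goes through with three changes.

- At $cw$, both $W_\Pi$ and the corresponding factor on the dual side become the Whittaker function supported on $\mathcal N\cdot\mathrm{GL}_N(\mathcal O)$. The identity of [BAS] is an identity of power series in the Satake parameters, so it specializes to this case.
- The power of the central character replaces $g$ in $\Theta^*$ by a fixed central translate. This changes the volumes in Proposition 3.5.4 only by bounded factors.
- In §3.6, the place $cw$ is counted with $T$.

The eigenfunction obtained is spherical at $w$, with the eigenvalues of $\Pi_w$. Hence $\Xi'$ has the required class at $w$. □

In particular, $\pi\boxtimes\pi'$ exists for all cuspidal $\pi,\pi'$ over every good field.

### 3.8. Modularity in the general case

Let $F=F^+(\sqrt{-d})$ be CM. Take a totally positive nonsquare $d'\in F^+$ that lies in the square class of $-d$ at each finite place ramified in $F/F^+$. Then $K=F(\sqrt{d'})$ is good. Any given finite place of $F$ splits in infinitely many such $K$.

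Over each $K$ the product $\pi_K\boxtimes\pi'_K$ exists, by applying §3.7 to the cuspidal summands. These products agree over composita, by [JS]. Theorem 2.3.1 gives a common descent to $F$. At a place $v$ where $\pi$ and $\pi'$ are unramified, choose $K$ in which $v$ splits. This shows that the descent is unramified at $v$ and has the right class.

If $F$ is totally real, we argue in the same way with its CM quadratic extensions. Uniqueness follows from [JS], and $(\gamma_v)$ from Lemma 3.2.1. This proves the existence part of Theorem M. □

## 4. Applications

Throughout this chapter, $F$ is totally real or CM.

### 4.1. The Ramanujan conjecture

For $\pi$ cuspidal and unramified at $v$, write $\mathrm Nv^{\theta_v(\pi)}$ for the largest modulus of an eigenvalue of $A_v(\pi)$. The following argument goes back to [La].

THEOREM 4.1.1. *The number $\theta_v(\pi)$ is the same at all unramified places. It is zero if $n\le4$. If $n=2$, then $\pi$ is tempered at every finite place.*

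*Proof.* By Theorem M, the $j$-fold product of $\pi$ exists. Write it as $\boxplus\,\kappa_i|\det|^{-s_i}$, and let $s(j)=\max s_i$. Each $\kappa_i$ satisfies $0\le\theta_v(\kappa_i)\le1/2$, by [JS]. Hence

$$s(j)\le j\,\theta_v(\pi)\le s(j)+\tfrac12.$$

So $\theta_v(\pi)=\lim s(j)/j$, which does not depend on $v$.

Let $n\le4$. Up to factors of modulus one, the inner coefficients of the characteristic polynomial of $A_v(\pi)$ are traces of $\pi$, of $\pi^\vee$, or of Kim's exterior square [Kim]. By Rankin-Selberg theory, for each $\eta>0$ they are $O(\mathrm Nv^\eta)$ on a set of places of density one. So $\inf_v\theta_v(\pi)=0$.

For $n=2$, a nontempered component is a twist of an unramified one. We may remove the twist by an idele class character and apply the unramified case. □

### 4.2. Products with forms on $\mathrm{GL}(2)$

*End of the proof of Theorem M.* Let $n=2$, and write $\Xi=\pi\boxtimes\pi'=\boxplus\,\kappa_i|\det|^{-s_i}$. By Theorem 4.1.1, the coefficients of $\log L^S(s,\Xi\times\overline\Xi)$ are at most four times those of $\log L^S(s,\pi'\times\overline{\pi'})$. So the former converges for $\Re s>1$. It has a singularity at $1+2\max s_i$, and therefore all $s_i\le0$. The central character is unitary, so all $s_i=0$.

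At a finite place, the parameters of $\Xi_v$ and of $\pi_v\otimes\pi'_v$ now both have exponents in $(-1/2,1/2)$. For either parameter, $L(s)$ has its poles in $\Re s<1/2$, and the dual factor at $1-s$ has its poles in $\Re s>1/2$. Hence $(\gamma_v)$ determines the $L$-factor, and then the $\varepsilon$-factor. □

COROLLARY 4.2.1. *For every $k$, the function $L^*(s,f_1\times\cdots\times f_k)$ of §1 is a product of partial standard $L$-functions of unitary cuspidal representations. It therefore has a meromorphic continuation and a functional equation, and it has no zero in $\Re s\ge1$.*

*Proof.* Apply the case $n=2$ of Theorem M repeatedly. □

## References

[AC] J. Arthur, L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Studies 120 (1989).

[ADP] S. Arias-de-Reyna, L. Dieulefait, J. Pérez, Automorphy of $\mathrm{GL}_2\otimes\mathrm{GL}_n$ in the self-dual case, arXiv:1611.06918.

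[Al] P. Allen, Deformations of polarized automorphic Galois representations and adjoint Selmer groups, Duke Math. J. 165 (2016).

[BAS] A. Ben-Artzi, D. Soudry, $L$-functions for $\mathrm U_m\times R_{E/F}\mathrm{GL}_n$ ($n\le[m/2]$), Contemp. Math. 488 (2009).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, Potential automorphy and change of weight, Ann. of Math. 179 (2014).

[Cal] F. Calegari, Even Galois representations and the Fontaine-Mazur conjecture II, J. Amer. Math. Soc. 25 (2012).

[Car] A. Caraiani, Monodromy and local-global compatibility for $l=p$, Algebra Number Theory 8 (2014).

[CG] G. Chenevier, W. T. Gan, Triality and functoriality, arXiv:2510.21169.

[CHT] L. Clozel, M. Harris, R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, Publ. IHÉS 108 (2008).

[CoPS] J. Cogdell, I. Piatetski-Shapiro, Converse theorems for $\mathrm{GL}_n$, Publ. IHÉS 79 (1994).

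[DH] P. Deligne, G. Henniart, Sur la variation, par torsion, des constantes locales d'équations fonctionnelles de fonctions $L$, Invent. Math. 64 (1981).

[Di] L. Dieulefait, Automorphy of $m$-fold tensor products of $\mathrm{GL}(2)$, arXiv:1212.4423.

[EGH] M. Emerton, T. Gee, F. Herzig, Weight cycling and Serre-type conjectures for unitary groups, Duke Math. J. 162 (2013).

[EM] A. Eskin, G. Margulis, Recurrence properties of random walks on finite volume homogeneous manifolds, in *Random walks and geometry* (2004).

[GGHL] J. Getz, M. Gu, C.-H. Hsu, S. Leslie, On triple product $L$-functions and the fiber bundle method, arXiv:2503.21648.

[HL] M. Harris, J.-P. Labesse, Conditional base change for unitary groups, Asian J. Math. 8 (2004).

[JPSS] H. Jacquet, I. Piatetski-Shapiro, J. Shalika, Conducteur des représentations du groupe linéaire, Math. Ann. 256 (1981).

[JS] H. Jacquet, J. Shalika, On Euler products and the classification of automorphic representations I, II, Amer. J. Math. 103 (1981).

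[Kim] H. Kim, Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$, J. Amer. Math. Soc. 16 (2003); Appendix 1 by D. Ramakrishnan.

[Kis] M. Kisin, Potentially semi-stable deformation rings, J. Amer. Math. Soc. 21 (2008).

[KLS] C. Khare, M. Larsen, G. Savin, Functoriality and the inverse Galois problem, Compos. Math. 144 (2008).

[KS] H. Kim, F. Shahidi, Functorial products for $\mathrm{GL}_2\times\mathrm{GL}_3$ and the symmetric cube for $\mathrm{GL}_2$, Ann. of Math. 155 (2002).

[La] R. Langlands, Problems in the theory of automorphic forms, Lecture Notes in Math. 170 (1970).

[Lab] J.-P. Labesse, Changement de base CM et séries discrètes, in *On the stabilization of the trace formula* (2011).

[LLLM] D. Le, B. Le Hung, B. Levin, S. Morra, Local models for Galois deformation rings and applications, Invent. Math. 231 (2023).

[LP] M. Larsen, R. Pink, Finite subgroups of algebraic groups, J. Amer. Math. Soc. 24 (2011).

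[Maz] B. Mazur, Modular curves and the Eisenstein ideal, Publ. IHÉS 47 (1977).

[Mi] D. Miličić, Asymptotic behavior of matrix coefficients of the discrete series, Duke Math. J. 44 (1977).

[Mok] C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, Mem. Amer. Math. Soc. 235 (2015).

[NT] J. Newton, J. Thorne, Symmetric power functoriality for holomorphic modular forms I, II, Publ. IHÉS 134 (2021).

[Ra] D. Ramakrishnan, Modularity of the Rankin-Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$, Ann. of Math. 152 (2000).

[Th] J. Thorne, A 2-adic automorphy lifting theorem for unitary groups over CM fields, Math. Z. 285 (2017).

[Wa] N. Wallach, *Real reductive groups II*, Academic Press (1992).
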